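\documentclass[a4paper, 11pt]{amsart}

\usepackage{enumitem, amsmath, amssymb, amsthm, mathtools, hyperref}
\usepackage[capitalize]{cleveref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sten}{\mathbb{S}_{10}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Periodicity and the duality defect conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the duality defect conjecture: a smooth non-linear subvariety of complex projective $N$-space of dimension greater than $2N/3$ has a hypersurface as its dual.  We also show that there are exactly two exceptions in dimension $2N/3$.  The proof rests on grading periodicity in quantum cohomology.
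\end{abstract}

\maketitle


\section{Introduction}

The hyperplanes tangent to a smooth projective variety $X \subset \P^N$ form its dual variety $X^*$.  This is usually a hypersurface, and always is when $X$ is a non-linear complete intersection.  Hartshorne \cite{Hartshorne} conjectured that $X$ must be a complete intersection if $\dim X > 2N/3$, and the resulting prediction that $X^*$ is a hypersurface in this range is known as the \emph{duality defect conjecture} \cite{Holme, Jorgenson}.  In this paper we prove it.  Our starting point is a technique from Smith's casebook of monotone Lagrangians \cite[Section 4]{Smith}: an invertible class of degree $2$ in quantum cohomology makes a cyclically graded Poincar\'e polynomial periodic, and this can be played off against what classical topology says about the same polynomial.  Smith uses it to bound minimal Maslov numbers and to show that Floer cohomology vanishes.  We apply it to an invertible class found by Biran and Jerby \cite{BiranJerby}, and it determines all of the Hodge numbers of a would-be counterexample.


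\subsection{Setup}
\label{sscSetup}

Throughout, $X \subset \P^N$ is a smooth connected complex projective variety which is not a linear subspace.  It has dimension $n$, codimension $c = N-n$, degree $d$, and normal bundle $\cN$.  We write $H$ for the hyperplane class on $X$ or on any of its subvarieties.  The \emph{defect} of $X$ is
\[
\delta \coloneqq N-1-\dim X^*,
\]
and when it is positive we put
\[
m \coloneqq (n-\delta)/2,
\]
which is known to be a positive integer.  We call $X$ \emph{non-degenerate} if it lies in no hyperplane.  Replacing $\P^N$ by the linear span of $X$ does not change $\delta$.

Two varieties play a special role: the Grassmannian $\Gr(2,5) \subset \P^9$, for which $(n,c,\delta) = (6,3,2)$, and the spinor tenfold $\Sten \subset \P^{15}$, for which $(n,c,\delta)=(10,5,4)$.


\subsection{Main results}

Our aim is to establish

\begin{mthm}[\cref{sscProofs}]
\label{mDefect}
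If $n > 2N/3$ then $X^*$ is a hypersurface.
\end{mthm}

Codimension $1$ is classical, and codimension $2$ was settled by Holme--Schneider \cite{HolmeSchneider} and Ein \cite{Ein}; see also \cite{Holme}.  In codimension $3$, Oaland checked particular values of $N$ by computer and Jorgenson \cite{Jorgenson} dealt with all odd $N$.  Jorgenson also bounded the degrees of possible counterexamples.  For varieties cut out scheme-theoretically by quadrics, Hartshorne's conjecture itself was proved by Ionescu--Russo \cite{IonescuRusso}.  To our knowledge the duality defect conjecture was open in every codimension $c \geq 3$.

The bound is sharp, and we can say exactly what happens on the boundary.

\begin{mthm}[\cref{sscProofs}]
\label{mBoundary}
If $n = 2N/3$ and $X^*$ is not a hypersurface then $X$ is projectively equivalent to $\Gr(2,5) \subset \P^9$ or $\Sten \subset \P^{15}$.
\end{mthm}

\Cref{secPrerequisites} collects the projective geometry that we need.  In \cref{secPoincare} we show that periodicity makes the primitive Betti numbers of $X$ symmetric about degree $m$.  The Barth--Larsen theorem kills those in low positive degree, and the symmetry then disposes of nearly all the others.

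\begin{mthm}[Proposition \ref{propSphere}]
Suppose $\delta > 0$, $m \geq 2$ and $n+\delta \geq 2c$.  Then the primitive cohomology of $X$ has rank $1$ in degrees $0$ and $2m$, and vanishes in all other degrees.
\end{mthm}

In \cref{secChern} we combine this with a divisibility property of Euler characteristics, which proves the conjecture when $\delta \leq 2$.  Larger defects are treated in \cref{secGenus}.  There we know the Hodge numbers of at least four consecutive linear sections of $X$, and the Riemann--Roch formula for them overdetermines the first three Chern classes.  The outcome is a classification which reaches beyond the range of the conjecture.

\begin{mthm}[Theorem \ref{thmClassification}]
Suppose $X$ is non-degenerate, $\delta \geq 2$ and $n + \delta \geq 2c$.  Then $X$ is the Segre variety $\P^1 \times \P^{n-1} \subset \P^{2n-1}$, the Grassmannian $\Gr(2,5) \subset \P^9$, or a smooth linear section of $\Sten \subset \P^{15}$ of codimension at most $2$.
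\end{mthm}


\section{Projective geometry prerequisites}
\label{secPrerequisites}


\subsection{Small codimension and positive defect}

We shall use three standard results.

\begin{thm}[Barth \cite{Barth}, Larsen \cite{Larsen}]
\label{thmBL}
Restriction $H^k(\P^N; \Z) \rightarrow H^k(X; \Z)$ is an isomorphism for $k \leq n-c$.  If $n > c$ then $X$ is simply connected.\hfill$\qed$
\end{thm}

\begin{thm}[Zak \cite{Zak}]
\label{thmZak}
We have $\delta \leq c-1$.  If $X$ is non-degenerate and $3n > 2(N-1)$ then $X$ is embedded by the complete linear system $|H|$.\hfill$\qed$
\end{thm}

\begin{thm}[Landman, Ein \cite{Ein}]
\label{thmEin}
If $\delta > 0$ then $m$ is a positive integer, and $X$ contains a line on which $c_1(X)$ has degree $(n+\delta+2)/2 = m+\delta+1$.\hfill$\qed$
\end{thm}

In particular, if $\delta > 0$ and $H^2(X; \Z) = \Z H$ then
\begin{equation}
\label{eqIndex}
c_1(X) = (m+\delta+1)H = (n+1-m)H.
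\end{equation}

At the very end, small values of $m$ will be handled by the following classifications.

\begin{thm}
\label{thmKnown}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{itmEin} \textup{(Ein \cite{Ein})} If $X$ is non-degenerate and $3 \leq \dim X = \dim X^* \leq 2N/3$ then $X$ is $\P^1 \times \P^{n-1} \subset \P^{2n-1}$, $\Gr(2,5) \subset \P^9$, or $\Sten \subset \P^{15}$.
\item\label{itmFujita} \textup{(Fujita \cite{Fujita})} If $H^2(X; \Z) = \Z H$, $c_1(X) = (n-1)H$ and $n \geq 6$, then $|H|$ embeds $X$ as a complete intersection or as $\Gr(2,5)$.
\item\label{itmMukai} \textup{(Mukai \cite{Mukai}; see also \cite{BKM})} If $H^2(X; \Z) = \Z H$, $c_1(X) = (n-2)H$ and $n \geq 8$, then $|H|$ embeds $X$ as a complete intersection, as $\Gr(2,6)$, or as a linear section of $\Sten$.\hfill$\qed$
\end{enumerate}
\end{thm}


\subsection{Linear sections}
\label{sscSections}

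Assume $\delta > 0$.  Since $X^*$ has codimension $\delta+1$, there are independent linear forms $\xi_1, \dots, \xi_{\delta+1}$ such that no non-zero combination of them defines a tangent hyperplane.  Any independent set of such combinations then cuts $X$ transversely, because a relation between their differentials at a common zero would give a tangent hyperplane.  Hence
\[
X_j \coloneqq X \cap \{\xi_1 = \dots = \xi_j = 0\}
\]
is smooth of dimension $n-j$ for $0 \leq j \leq \delta+1$.  Moreover, for $j \leq \delta-1$, every member of the pencil on $X_j$ spanned by $\xi_{j+1}$ and $\xi_{j+2}$ is smooth.

The next statement goes back to Landman; see \cite{Kleiman}.

\begin{lem}
\label{lemLandman}
We have $b_n(X) = b_{n-2}(X)$, and $b_k(X_j) = b_k(X)$ whenever $j \leq \delta+1$ and $k \leq \dim X_j$.
\end{lem}
\begin{proof}
Fix $j \leq \delta-1$, write $Y, Y', Y''$ for $X_j, X_{j+1}, X_{j+2}$, and let $r = \dim Y \geq 3$.  The blow-up of $Y$ along $Y''$ is a smooth projective family over $\P^1$ with fibre $Y'$.  Its Leray spectral sequence degenerates by Deligne's theorem, so for all $k$
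\[
b_k(Y) + b_{k-2}(Y'') = b_k(Y') + b_{k-2}(Y').
\]
Taking $k=r-1$ and using the Lefschetz hyperplane theorem gives $b_{r-1}(Y) = b_{r-1}(Y')$.  Taking $k=r$ and using Poincar\'e duality on $Y'$ gives
\[
b_r(Y) + b_{r-2}(Y'') = 2b_{r-2}(Y') = 2b_{r-2}(Y).
\]
By the hard Lefschetz and hyperplane theorems, each term on the left is at least $b_{r-2}(Y)$, so both are equal to it.  Letting $j$ vary, we obtain the first claim and also the second in the middle degree $k = \dim X_j$.  Below the middle degree the second claim is the hyperplane theorem.
\end{proof}


\section{The Poincar\'e polynomial}
\label{secPoincare}

We now bring in symplectic topology.  In \cref{sscInvertible,sscPeriodicity} we assume that
\begin{equation}
\label{eqPrime}
\delta > 0, \quad n \geq 4, \quad \pi_1(X) = 1, \quad \text{and} \quad H^2(X; \Z) = \Z H.
\end{equation}


\subsection{An invertible class}
\label{sscInvertible}

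Let $\Sigma = X_1$, equipped with the Fubini--Study form.  It is simply connected with $H^2(\Sigma; \Z) = \Z H$, and by \eqref{eqIndex} it is monotone with minimal Chern number
\[
C \coloneqq m+\delta = (n+\delta)/2 \geq 3.
\]
We write $QH^*(\Sigma)$ for $H^*(\Sigma; \Z)/\text{torsion}$ with the quantum product, after setting the Novikov variable to $1$.  This is a $\Z/2C$-graded ring.

A Hamiltonian fibration over $S^2$ with fibre $\Sigma$ has a \emph{Seidel element} in $QH^*(\Sigma)$.  It is the sum, over all classes of sections, of the Poincar\'e dual of the cycle swept out in one fibre by the pseudoholomorphic sections in that class.  It is invertible, with inverse the Seidel element of the fibration clutched by the inverse loop; see \cite{Seidel, LMP} and \cite[Section 11.4]{McDuffSalamon}.  Because $\Sigma$ is monotone, the counts involved are intersection numbers of pseudocycles, so this holds over $\Z$.

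The following is the main result of \cite{BiranJerby}.  Everything depends on it, so we recall the argument.

\begin{prop}[Biran--Jerby]
\label{propBJ}
The class $H$ is invertible in $QH^*(\Sigma)$.
\end{prop}
\begin{proof}
Consider
\[
\widetilde{X} = \{(x, [s:t]) \in X \times \P^1 : s\xi_1(x) + t\xi_2(x) = 0\}.
\]
Its projection to $\P^1$ is a submersion with K\"ahler total space and simply connected fibre $\Sigma$, so it is a Hamiltonian fibration.  By adjunction its vertical first Chern class is $CH - F$, where $F$ is the class of a fibre.  A class of sections is determined by its degree $a$ against $H$, and the corresponding moduli space has virtual complex dimension $(n-1) + (Ca-1)$.

If $a \geq 1$ then this exceeds the dimension of $\Sigma$, so the class contributes nothing.  Every holomorphic section has non-negative degree and every bubble in a fibre has positive degree.  There are therefore no stable curves with $a<0$, and those with $a=0$ are the constant sections $\{x\} \times \P^1$ for $x \in X_2$.  The normal bundle of such a section is the kernel of a surjection $T_xX \otimes \cO \rightarrow \cO(1)$.  It is thus $\cO^{\oplus (n-2)} \oplus \cO(-1)$, and the section is regular.  So the Seidel element is Poincar\'e dual to $X_2 \subset \Sigma$, which is to say that it equals $H$.
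\end{proof}

\begin{lem}
\label{lemIndivisible}
For $0 \leq j < C$ the class $H^j$ is indivisible in $H^{2j}(X; \Z)/\textup{torsion}$.
\end{lem}
\begin{proof}
It is enough to prove this after restricting to $\Sigma$.  Quantum corrections lower the degree by at least $2C$, so the classical power $H^j$ agrees with the quantum power, which is invertible.  If a prime divided it then the same prime would divide $1$.
\end{proof}


\subsection{Periodicity and primitive cohomology}
\label{sscPeriodicity}

\begin{defn}
The \emph{primitive Poincar\'e polynomial} of $X$ is
\[
p(S) = \sum_{k=0}^n p_k S^k, \quad \text{where } p_k = b_k(X) - b_{k-2}(X).
\]
\end{defn}

\begin{prop}
\label{propSymmetry}
We have $p(S) = S^{2m}p(S^{-1})$.
\end{prop}
\begin{proof}
Let $P(S)$ be the Poincar\'e polynomial of $\Sigma$.  As in \cite[Section 4.1]{Smith}, we consider its image in $\Z[S]/(S^{2C}-1)$, which records the ranks of the graded pieces of $QH^*(\Sigma)$.  Multiplication by $H$ is an isomorphism of degree $2$, so
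\[
(1-S^2)P(S) \equiv 0 \mod (S^{2C}-1).
\]
By Lemma \ref{lemLandman} we have $p_n=0$, and $p_0, \dots, p_{n-1}$ are also the primitive Betti numbers of $\Sigma$.  The Lefschetz decomposition on $\Sigma$ therefore gives
\[
(1-S^2)P(S) = \sum_{k=0}^{n-1} p_k (S^k - S^{2n-k}).
\]
Since $n = m+C$ we deduce that
\[
p(S) \equiv S^{2m}p(S^{-1}) \mod (S^{2C}-1).
\]
All exponents on either side lie between $1-\delta$ and $n-1$.  This range contains only $2C-1$ integers, so they are distinct modulo $2C$ and the congruence is an equality.
\end{proof}

\begin{rmk}
The periodicity of the cyclically graded Betti numbers of $\Sigma$ was already observed by Biran and Jerby \cite{BiranJerby}.  Proposition \ref{propSymmetry} recasts it in a form that can be compared with Theorem \ref{thmBL}.
\end{rmk}


\subsection{Small codimension}

From now on our working hypothesis is
\begin{equation}
\label{eqStar}
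\delta > 0, \quad m \geq 2, \quad \text{and} \quad n + \delta \geq 2c. \tag{$*$}
\end{equation}
The last inequality is equivalent to $n-c \geq m$.  Since $n = 2m+\delta \geq 5$, Theorem \ref{thmBL} shows that \eqref{eqStar} implies \eqref{eqPrime}.

\begin{prop}
\label{propSphere}
Under \eqref{eqStar} we have $p(S) = 1+S^{2m}$.  Moreover, for $j<m$ the group $H^{2j}(X; \Z)/\textup{torsion}$ is generated by $H^j$.
\end{prop}
\begin{proof}
Theorem \ref{thmBL} gives $p_0=1$ and $p_k = 0$ for $0 < k \leq m$, and Proposition \ref{propSymmetry} determines the remaining coefficients.  For $j<m$ the group in question thus has rank $1$, and Lemma \ref{lemIndivisible} supplies a generator.
\end{proof}

It is convenient to label the linear sections by their first Chern class.  For $m \leq i \leq m+\delta+1$ let
\[
Y_i \coloneqq X_{m+\delta+1-i}, \quad \text{so that} \quad c_1(Y_i) = iH \quad \text{and} \quad \dim Y_i = m+i-1.
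\]

\begin{lem}
\label{lemHodge}
Under \eqref{eqStar} the Hodge numbers of $Y_i$ vanish off the diagonal, and
\[
\sum_q h^{q,q}(Y_i) \, z^q = \sum_{q=0}^{m+i-1} z^q + \sum_{q=m}^{i-1} z^q.
\]
In particular, $Y_i$ has Euler characteristic $2i$.
\end{lem}
\begin{proof}
By Lemma \ref{lemLandman} and Proposition \ref{propSphere}, the primitive cohomology of $Y_i$ has rank $1$ in degree $0$, has rank $1$ in degree $2m$ if $i>m$, and otherwise vanishes.  A Hodge structure of rank $1$ and weight $2m$ has type $(m,m)$.  Now apply the Lefschetz decomposition.
\end{proof}


\subsection{Worked example: homogeneous varieties}

For $k \geq 2$ the Pl\"ucker embedding of $\Gr(2, 2k+1)$ satisfies \eqref{eqPrime}, with $n=4k-2$, $\delta = 2$ and $m = 2k-2$.  Counting Schubert cells gives
\[
p(S) = 1 + S^4 + S^8 + \dots + S^{4k-4},
\]
which has the symmetry required by Proposition \ref{propSymmetry}.  The spinor tenfold has $m=3$ and Poincar\'e polynomial $(1+S^2)(1+S^4)(1+S^6)(1+S^8)$, so $p(S) = 1+S^6$.  Both $\Gr(2,5)$ and $\Sten$ satisfy \eqref{eqStar}, and in each case $p$ has the two terms predicted by Proposition \ref{propSphere}.


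\section{Chern classes of the normal bundle}
\label{secChern}

Modulo torsion, the first class on $X$ which is not a multiple of a power of $H$ appears in degree $2m$.  If the rank of $\cN$ is small then its Chern classes cannot involve this class, and that is enough for a contradiction.

\begin{prop}
\label{propCodim}
Under \eqref{eqStar} we have $c > m$.
\end{prop}
\begin{proof}
Suppose that $c \leq m$, and work modulo torsion.  For $j<c$, Proposition \ref{propSphere} shows that $c_j(\cN)$ is an integer multiple of $H^j$.  The self-intersection formula gives $c_c(\cN) = dH^c$.  Hence the total Chern classes
\[
c(X) = (1+H)^{N+1}/c(\cN) \quad \text{and} \quad c(X_1) = c(X)|_{X_1}/(1+H)
\]
are polynomials in $H$ with integer coefficients.  It follows that $d$ divides the Euler characteristics of both $X$ and $X_1$.  These differ by $2$, by Lemma \ref{lemHodge}, so $d \leq 2$.  As $X$ is not linear, it must be a smooth quadric hypersurface in its span.  But then $\delta = 0$, contrary to \eqref{eqStar}.
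\end{proof}

\begin{rmk}
The approach of \cite{Holme, Jorgenson} also treats the Chern classes of $\cN$ as integers, and seeks a contradiction from the vanishing of the top Segre classes of $\cN(-1)$.  The additional input here is the exact value of two Euler characteristics.
\end{rmk}


\section{The \texorpdfstring{$\chi_y$}{chi-y}-genus}
\label{secGenus}

When $\delta$ is large, $c$ can exceed $m$ even though $n>2c$, so we need more than the Euler characteristic.  We assume \eqref{eqStar} until the end of \cref{sscBound}.


\subsection{Two Chern number identities}

Let $\tau_r(Y_i)$ denote the sum of the $r$th powers of the Chern roots of $TY_i$, so that $\tau_1(Y_i) = iH$.  Define
\[
E_r(i) = \int_{Y_i} c(Y_i) \, H^r.
\]
We shall also need the abbreviations
\[
e = 3m^2-m, \quad f = 15m^4-m, \quad A(i) = i^2-i+e, \quad B(i) = i^4-i+f.
\]

\begin{lem}
\label{lemIdentities}
Suppose $\tau_2(Y_i) = t_2H^2$ and $\tau_3(Y_i) = t_3H^3$ in rational cohomology, for some $t_2, t_3 \in \Q$.  Then $E_1(i) = A(i)$ and
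\begin{equation}
\label{eqQuartic}
i\big(5A(i)^2+4A(i)-2B(i)\big) = (10i^2-6t_2)E_2(i) - 4t_3E_3(i).
\end{equation}
\end{lem}
\begin{proof}
Let $r = m+i-1$ be the dimension of $Y_i$ and let $x_1, \dots, x_r$ be its Chern roots.  The Hirzebruch--Riemann--Roch theorem \cite{Hirzebruch} says that
\[
\sum_q \chi(Y_i, \Omega^q) \, y^q = \int_{Y_i} \prod_{k=1}^r \frac{x_k (1+y\exp(-\lambda x_k))}{1-\exp(-\lambda x_k)}
\]
for $\lambda = 1$, and by homogeneity the right-hand side is independent of $\lambda \neq 0$.  Put $\lambda = 2\eps$ and $y = -\exp(-2\eps)$, and multiply by $\exp(r\eps)$.  By Lemma \ref{lemHodge} the left-hand side becomes
\[
\frac{\sinh((i+m)\eps) + \sinh((i-m)\eps)}{\sinh \eps} = \frac{2\sinh(i\eps)\cosh(m\eps)}{\sinh \eps}.
\]
Writing $\sigma(z) = \sinh(z)/z$ and dividing by $\sigma(\eps)^r$, we arrive at
\[
2i \, \frac{\sigma(i\eps)\cosh(m\eps)}{\sigma(\eps)^{m+i}} = \int_{Y_i} c(Y_i) \prod_{k=1}^r \frac{\sigma(\eps(1+x_k))}{\sigma(\eps x_k)\sigma(\eps)}.
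\]
Modulo $z^6$ we have $\log \sigma(z) = z^2/6 - z^4/180$ and $\log\cosh z = z^2/2 - z^4/12$.  So modulo $\eps^6$
\[
2i \exp\Big( \frac{A(i)}{6}\eps^2 - \frac{B(i)}{180}\eps^4 \Big) = \int_{Y_i} c(Y_i) \exp\Big( \frac{\tau_1}{3}\eps^2 - \frac{4\tau_1+6\tau_2+4\tau_3}{180}\eps^4 \Big).
\]
The coefficients of $\eps^2$ give $E_1(i) = A(i)$.  Those of $\eps^4$, multiplied by $180$, give
\[
5iA(i)^2 - 2iB(i) = 10i^2E_2(i) - 4iE_1(i) - 6t_2E_2(i) - 4t_3E_3(i),
\]
which rearranges to \eqref{eqQuartic}.
\end{proof}

\begin{rmk}
The $\eps^2$ term is the identity of Libgober--Wood \cite{LibgoberWood}, and the higher terms of the expansion at $y=-1$ were studied by Salamon \cite{Salamon}.  The idea of comparing the Libgober--Wood identities of a manifold and a divisor in it was used by Peternell \cite{Peternell} for compactifications of affine space.
\end{rmk}


\subsection{Worked example: the spinor fivefold}

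As a check on the constants, take $X = \Sten$ and $i=m=3$.  Then $Y_3$ is a fivefold of degree $12$ whose rational cohomology is generated by $H$, with
\[
c_1 = 3H, \quad c_2 = 5H^2, \quad c_3 = \tfrac{25}{6}H^3, \quad c_4 = \tfrac{5}{2}H^4.
\]
Thus $t_2=-1$, $t_3 = -11/2$ and $(E_1, E_2, E_3) = (30, 50, 60)$.  We have $A(3) = 30$ and $B(3) = 1290$, and both sides of \eqref{eqQuartic} equal $6120$.


\subsection{Varying the linear section}
\label{sscBound}

\begin{prop}
\label{propBound}
If \eqref{eqStar} holds and $\delta \geq 2$ then $m \leq 3$.
\end{prop}
\begin{proof}
Suppose for contradiction that $m \geq 4$.  By Proposition \ref{propSphere} the integral classes $\tau_2(X)$ and $\tau_3(X)$ are, modulo torsion, integer multiples of $H^2$ and $H^3$.  Passing to a hyperplane section subtracts $H^r$ from $\tau_r$, so there are integers $u$ and $v$, independent of $i$, such that
\[
\tau_2(Y_i) = (i+u)H^2 \quad \text{and} \quad \tau_3(Y_i) = (i+v)H^3.
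\]
Lemma \ref{lemIdentities} therefore applies to every $Y_i$.

From $c(Y_i)|_{Y_{i-1}} = (1+H)c(Y_{i-1})$ we get $E_r(i) = E_r(i-1) + E_{r-1}(i-1)$ for $r \geq 1$ and $i > m$.  Starting from $E_1(i) = 2\binom{i}{2}+e$, we find constants $\alpha$ and $\beta$ such that
\[
E_2(i) = 2\binom{i}{3} + ei + \alpha \quad \text{and} \quad E_3(i) = 2\binom{i}{4} + e\binom{i}{2} + \alpha i + \beta
\]
for $m \leq i \leq m+\delta+1$.  Use these formulae to regard
\[
R(i) \coloneqq (10i^2-6i-6u)E_2(i) - 4(i+v)E_3(i) - i\big(5A(i)^2+4A(i)-2B(i)\big)
\]
as a polynomial in $i$.  Its quintic terms cancel, and the remaining coefficients, with $R_k$ multiplying $i^k$, are
\begin{align*}
R_4 &= -v/3,\\
R_3 &= 2(v-u-e),\\
R_2 &= 6(\alpha+u+e) - v(2e+11/3),\\
R_1 &= -6\alpha - 4\beta - u(4+6e) + v(2+2e-4\alpha) - (5e^2+4e-2f),\\
R_0 &= -6u\alpha - 4v\beta.
\end{align*}
By \eqref{eqQuartic} and the assumption $\delta \geq 2$, this polynomial vanishes at $m$, $m+1$, $m+2$ and $m+3$.  Hence it equals $-v/3$ times
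\begin{multline}
\label{eqProduct}
i^4 - (4m+6)i^3 + (6m^2+18m+11)i^2 \\ - (4m^3+18m^2+22m+6)i + m(m+1)(m+2)(m+3).
\end{multline}
Comparing the coefficients of $i^3$ and then $i^2$ gives
\begin{equation}
\label{eqUAlpha}
u = -e - \tfrac{2}{3}mv \quad \text{and} \quad \alpha = \tfrac{2}{3}m(m-1)v.
\end{equation}

First suppose that $v=0$, so $u = m-3m^2$.  The Euler and normal bundle sequences show that $\cN(-1)$ is a quotient of $\cO^{\oplus(N+1)}$, with kernel an extension of $TX(-1)$ by $\cO(-1)$.  The Chern roots of this kernel have sum $-mH$, and their squares have sum $(u+m)H^2$.  Therefore
\[
c_2(\cN(-1)) = \tfrac{1}{2}(m^2+m+u)H^2 = (m-m^2)H^2.
\]
This has negative degree, which is impossible for a globally generated bundle.

Now suppose that $v \neq 0$.  Comparing constant terms and dividing by $v$ gives
\[
4\beta = \tfrac{1}{3}m(m+1)(m+2)(m+3) - 4m(m-1)u.
\]
Substitute this and \eqref{eqUAlpha} into the one remaining equation,
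\[
R_1 = \tfrac{1}{3}v(4m^3+18m^2+22m+6).
\]
After dividing by $4m/3$ it reads
\[
2(m-1)v(v-3m-1) = 20m^3+6m^2-5m-3,
\]
or equivalently
\[
2v(v-3m-1) = 20m^2+26m+21 + \frac{18}{m-1}.
\]
Since $v$ is an integer, $18/(m-1)$ must be an odd integer, and as $m \geq 4$ this leaves $m=7$ or $m=19$.  In these cases the equation becomes $(v-11)^2 = 714$ or $(v-29)^2 = 4709$ respectively.  Neither right-hand side is a square, so again we have a contradiction.
\end{proof}

\begin{rmk}
If $\delta \geq 3$ then $R$ has five roots, so $v=0$ immediately.  The last paragraph of the proof is only needed when $\delta=2$.
\end{rmk}


\subsection{Completing the proofs}
\label{sscProofs}

\begin{thm}
\label{thmClassification}
Suppose $X$ is non-degenerate, $\delta \geq 2$ and $n + \delta \geq 2c$.  Then $X$ is $\P^1 \times \P^{n-1} \subset \P^{2n-1}$, or $\Gr(2,5) \subset \P^9$, or a smooth linear section of $\Sten \subset \P^{15}$ of codimension at most $2$.
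\end{thm}
\begin{proof}
If $m=1$ then $\delta = n-2$, so $n \geq 4$.  The hypothesis gives $c \leq n-1$ and Theorem \ref{thmZak} gives $c \geq n-1$.  Thus $N = 2n-1$ and $\dim X^* = n \leq 2N/3$.  The only variety in Theorem \ref{thmKnown}\ref{itmEin} with $m=1$ is the Segre variety.

Otherwise \eqref{eqStar} holds, so $m$ is $2$ or $3$ by Proposition \ref{propBound}, and $n \geq 2m+2$.  By \eqref{eqIndex} we can apply part \ref{itmFujita} or \ref{itmMukai} of Theorem \ref{thmKnown}.  Proposition \ref{propSphere} excludes complete intersections, which have no primitive cohomology in degree $2m<n$.  It also excludes $\Gr(2,6)$, which would have $m=3$ but has $p_4=1$.  So $|H|$ embeds $X$ as $\Gr(2,5) \subset \P^9$, or as a linear section of $\Sten$ spanning $\P^{n+5}$ with $n \geq 8$.

If the given embedding were not by the complete linear system then we would have $N \leq 8$ in the first case and $N \leq n+4$ in the second.  Either way $3n > 2(N-1)$, contradicting Theorem \ref{thmZak}.
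\end{proof}

\begin{proof}[Proof of Theorem \ref{mDefect}]
The hypothesis says that $n>2c$, and it persists if we replace $\P^N$ by the span of $X$, so we may assume that $X$ is non-degenerate.  Suppose that $\delta>0$.  Theorem \ref{thmZak} gives $c \geq 2$ and
\[
2m = n-\delta \geq (2c+1)-(c-1) \geq 4,
\]
so \eqref{eqStar} holds.  If $\delta \leq 2$ then $2c < n \leq 2m+2$, so $c \leq m$, contradicting Proposition \ref{propCodim}.  If $\delta \geq 3$ then $X$ appears in Theorem \ref{thmClassification}.  But the varieties listed there have $(n,c)$ equal to $(n,n-1)$ with $n \geq 4$, or $(6,3)$, or $(n,5)$ with $n \leq 10$, and none of these satisfies $n>2c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mBoundary}]
Now $n=2c$ and $\delta>0$.  Applying Theorem \ref{mDefect} in the span of $X$ shows that $X$ is non-degenerate.  By Theorem \ref{thmEin} the defect has the same parity as $n$, so $\delta \geq 2$ and Theorem \ref{thmClassification} applies.  The only varieties listed there with $n=2c$ are $\Gr(2,5)$ and $\Sten$.
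\end{proof}

\begin{rmk}
For Theorem \ref{mDefect} alone, very little of Theorem \ref{thmKnown} is required.  The inequalities $n>2c$, $3 \leq \delta \leq c-1$ and $m \leq 3$ leave only $(n,c,\delta) = (9,4,3)$, and it is just this case that uses Mukai's classification.  In the range $n+\delta \geq 2c$, the one situation that we have not classified is $\delta=1$ and $n=2c-1$.  It is realised by $\P^1 \times \P^2$ and by the smooth hyperplane section of $\Gr(2,5)$.
\end{rmk}


\end{document}
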